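\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\dhom}{\mathsf{hom}}
\newcommand{\Fac}{\mathsf{Fac}\,}
\newcommand{\add}{\mathsf{add}\,}
\newcommand{\rad}{\mathsf{rad}\,}

\title{\textbf{On $\tau$-tilting finite triangular algebras and\\ the second brick-Brauer--Thrall conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

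\begin{document}
\maketitle

\begin{abstract}
We prove that a $\tau$-tilting infinite triangular algebra has infinitely many bricks of one dimension, and that its $g$-vector fan misses a lattice point. This settles the second brick-Brauer--Thrall conjecture and Demonet's conjecture for all algebras with an acyclic quiver, and more generally for all algebras whose indecomposable projective modules are bricks. The main step is to exclude critical subposets around each vertex, which gives every module a resolution of length one by modules from a finite list. Trivial extensions and tensor products with local algebras are treated as applications.

\medskip\noindent\textit{Keywords:} $\tau$-tilting finite, bricks, triangular algebras, $g$-vector fan, critical posets.
\end{abstract}

\section{Introduction}
Throughout, $K$ is an algebraically closed field and $A$ is a basic finite-dimensional $K$-algebra with a complete set $e_1,\dots,e_n$ of primitive orthogonal idempotents. Modules are finite-dimensional right modules, and $P_v:=e_vA$. The algebra $A$ is triangular if its quiver has no loops and no oriented cycles.

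Adachi, Iyama and Reiten \cite{AIR} introduced $\tau$-tilting modules, and Demonet, Iyama and Jasso \cite{DIJ} began the study of algebras having only finitely many basic ones. They showed that these $\tau$-tilting finite algebras are exactly the algebras with finitely many bricks, a brick being a module $B$ with $\End_A(B)=K$. Asai \cite{Asai} showed that they are also the algebras whose $g$-vector fan covers $\mathbb{R}^n$. Two conjectures predict that much less is needed in each of these characterizations.
\begin{itemize}
\item \emph{The second brick-Brauer--Thrall conjecture} (Mousavand \cite{Mo}, Schroll, Treffinger and Valdivieso \cite{STV}). If $A$ has finitely many bricks in each dimension, then $A$ is $\tau$-tilting finite.
\item \emph{Demonet's conjecture} (\cite[Question 3.49]{De}). If the $g$-vector fan of $A$ contains $\mathbb{Z}^n$, then $A$ is $\tau$-tilting finite.
\end{itemize}

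Both are open in general; see \cite{MP-survey,Pf,Asai2} for their history and related problems. Mousavand and Paquette \cite{MP-E} recently proved that the second conjecture implies the first. The first is known for special biserial algebras \cite{STV} and biserial algebras \cite{MP-biserial}, among other classes. Among triangular algebras, it holds in the classes where $\tau$-tilting finiteness is detected by tame concealed algebras, such as strongly simply connected algebras \cite{Wang} and incidence algebras \cite{BGR}. It has also been checked for certain one-point extensions of path algebras of type $\mathbb{A}$ \cite{Wang2}. To our knowledge, neither conjecture was known for triangular algebras in general.

\paragraph{1.1 Motivations.} Our starting point is the idea used by Wang \cite{Wang} for simply connected algebras. Since $\tau$-tilting finiteness passes to quotients and idempotent truncations, it forbids critical subcategories, and a classical Tits form criterion then yields representation-finiteness. This cannot work for an arbitrary triangular algebra, which may be $\tau$-tilting finite and representation-infinite (see Section 5).

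We therefore apply the idea to one vertex at a time. Under the hypothesis of either conjecture, the morphisms starting at a vertex of a triangular algebra form a poset, and so do the morphisms ending there. These posets describe quotient algebras of $A$, so they contain no critical subposets. It turns out that this local information is enough to control all $A$-modules.

\paragraph{1.2 Main results.} We only need the condition
\begin{equation}\tag{$*$}\label{star}
e_vAe_v=Ke_v\quad\text{for all } 1\leqslant v\leqslant n,
\end{equation}
which says that every $P_v$ is a brick. It holds for every triangular algebra, whatever its relations and representation type. Our first main result establishes both conjectures under this condition.

\begin{theorem}[Theorem \ref{main}]
Suppose that $A$ is triangular or, more generally, satisfies \eqref{star}. Then the following are equivalent.
\begin{enumerate}
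\item[(1)] $A$ is $\tau$-tilting finite.
\item[(2)] For each $d$, there are only finitely many bricks of dimension $d$, up to isomorphism.
\item[(3)] The $g$-vector fan of $A$ contains $\mathbb{Z}^n$.
\end{enumerate}
\end{theorem}

Let $\Fac P_v$ be the category of modules generated at the vertex $v$. Our second main result is the substitute for representation-finiteness on which the first one rests.

\begin{theorem}[Proposition \ref{local-finite} and Theorem \ref{resolution}]
Suppose that $A$ satisfies \eqref{star} and that its $g$-vector fan contains $\mathbb{Z}^n$. Then each $\Fac P_v$ has only finitely many indecomposable modules, and every $A$-module $N$ has an exact sequence
\[0\longrightarrow V^1\longrightarrow V^0\longrightarrow N\longrightarrow 0\]
in which $V^0$ and $V^1$ are direct sums of modules from $\Fac P_1,\dots,\Fac P_n$.
\end{theorem}

As consequences, Enomoto's semibrick conjecture and the conjecture on rigid bricks hold for triangular algebras, and the $\tau$-tilting finiteness of a triangular algebra over $\overline{\mathbb{Q}}$ is decidable.

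Section 2 collects what we need about projective presentations and posets. Section 3 excludes critical subposets and proves Theorem 1.2. Section 4 deduces Theorem 1.1 and gives the applications. Section 5 contains an example.

\section{Preliminaries}
We write $\dhom(X,Y):=\dim_K\Hom_A(X,Y)$. For a module $M$, we let $\add M$ and $\Fac M$ consist of the direct summands and the quotients, respectively, of the modules $M^r$. We identify the Grothendieck group of projective modules with $\mathbb{Z}^n$ through the basis $P_1,\dots,P_n$. For $x\in\mathbb{R}^n$ and a module $X$, we put
\[x(X):=\langle x,\underline{\dim}\,X\rangle=\textstyle\sum_v x_v\dim_K Xe_v.\]
Inequalities between vectors are meant coordinatewise.

\subsection{Presentations and the $g$-vector fan}
A \emph{presentation} is a morphism $f:P^1\rightarrow P^0$ of projective modules, viewed as a two-term complex in $\mathsf{K^b}(\mathsf{proj}\,A)$. Its class is $[f]:=[P^0]-[P^1]\in\mathbb{Z}^n$. With $\nu$ the Nakayama functor, we set
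\[M_f:=\mathsf{coker}\,f,\qquad \tau_f:=\mathsf{ker}\,\nu f,\qquad \E(f,X):=\mathsf{coker}\,\Hom_A(f,X);\]
compare \cite{DF}. The functor $\E(f,-)$ is right exact, and $\Ext_A^1(M_f,X)$ is a subspace of $\E(f,X)$. Moreover,
\begin{equation}\label{euler}
[f](X)=\dhom(M_f,X)-\dim_K\E(f,X),\qquad \dim_K\E(f,X)=\dhom(X,\tau_f).
\end{equation}

We call $f$ \emph{rigid} if $\E(f,M_f)=0$. This means that $f$ is presilting, or equivalently that the linear map
\begin{equation}\label{tangent}
\End_A(P^0)\times\End_A(P^1)\longrightarrow\Hom_A(P^1,P^0),\qquad (a,b)\longmapsto af-fb,
\end{equation}
is surjective. A rigid presentation is \emph{silting} if it has $n$ non-isomorphic indecomposable summands in $\mathsf{K^b}(\mathsf{proj}\,A)$. For rigid $f$, let $C(f)\subseteq\mathbb{R}^n$ be the closed cone spanned by the classes of its indecomposable summands. These cones form the \emph{$g$-vector fan}.

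\begin{proposition}[{\cite[Proposition 2.5, Theorem 2.10, Corollary 2.13, Theorems 3.2 and 5.1]{AIR}}]\label{air}
Let $f$ be a rigid presentation.
\begin{enumerate}
\item[(1)] $f$ is homotopy equivalent to a presentation whose two terms have no common non-zero direct summand.
\item[(2)] $f$ is a direct summand of a silting presentation.
\item[(3)] If $f$ is silting, then the classes of its indecomposable summands form a basis of $\mathbb{Z}^n$, and $\Fac M_f=\{X\mid \E(f,X)=0\}$ is a torsion class.
\end{enumerate}
\end{proposition}

\begin{proposition}[{\cite[Theorem 4.2]{DIJ}, \cite[Theorem 4.7]{Asai}}]\label{finite}
The following are equivalent: $A$ is $\tau$-tilting finite; $A$ has finitely many bricks up to isomorphism; the cones $C(f)$ cover $\mathbb{R}^n$.
\end{proposition}

The next formula is well known; see \cite{Fei} for more general versions.

\begin{lemma}\label{tropical}
Let $f$ be rigid of class $x$, and let $X$ be a module.
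\begin{enumerate}
\item[(1)] If $X\in\Fac M_f$, then $\E(f,X)=0$ and $\dhom(M_f,X)=x(X)$.
\item[(2)] $\dhom(M_f,X)=\max\{x(Y)\mid Y\text{ is a submodule of }X\}$.
\item[(3)] $\E(f,X)=0$ if and only if $x(X')\geqslant0$ for every quotient $X'$ of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Right exactness and \eqref{euler} give (1). For $Y\subseteq X$ we have $x(Y)\leqslant\dhom(M_f,Y)\leqslant\dhom(M_f,X)$. Both are equalities when $Y$ is the sum of the images of all maps $M_f\rightarrow X$. This proves (2). Hence $\dim_K\E(f,X)=\max_Y(-x(X/Y))$, which gives (3).
\end{proof}

\subsection{E-finite algebras}
\begin{definition}[see \cite{AI}]
The algebra $A$ is \emph{E-finite} if every $x\in\mathbb{Z}^n$ is the class of a rigid presentation.
\end{definition}

By Proposition \ref{air}, $A$ is E-finite if and only if its $g$-vector fan contains $\mathbb{Z}^n$. The following lemma will be our tool for excluding critical configurations.

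\begin{lemma}\label{inequality}
Let $A$ be E-finite and $\bar A=A/I$ a quotient algebra. Then $\bar A$ is E-finite. If $\bar P^0$ and $\bar P^1$ are projective $\bar A$-modules without a common non-zero direct summand, and not both zero, then
\[\dhom(\bar P^0,\bar P^0)+\dhom(\bar P^1,\bar P^1)>\dhom(\bar P^1,\bar P^0).\]
\end{lemma}
\begin{proof}
Let $P^i$ be the projective cover of $\bar P^i$ over $A$. By Proposition \ref{air} (1), there is a rigid $f:P^1\rightarrow P^0$. Every map $\bar P^1\rightarrow\bar P^0$ lifts to $P^1\rightarrow P^0$, so \eqref{tangent} is also surjective for $f\otimes_A\bar A$. This proves the first claim. The inequality follows because $(1,1)$ lies in the kernel.
\end{proof}

The following result is due to Mousavand and Paquette \cite{MP-E}, who obtain stable modules and not merely bricks. We include a proof by an incidence count in the manner of \cite{CB}.

\begin{proposition}\label{discrete}
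If $A$ has only finitely many bricks in each dimension, then $A$ is E-finite.
\end{proposition}
\begin{proof}
Write $x=[P^0]-[P^1]$, and suppose that no $f$ in $H:=\Hom_A(P^1,P^0)$ is rigid. By \eqref{euler}, for each $f$ some non-zero module is both a quotient of $M_f$ and a submodule of $\tau_f$. One of smallest dimension is a brick, since the image of any non-zero endomorphism has the same property. Thus $H$ is covered by the sets
\[H_B:=\{f\in H\mid B\text{ is a quotient of }M_f\text{ and }\E(f,B)\neq0\},\]
where $B$ runs through the finitely many bricks of dimension at most $\dim_KP^0$. Fix $B$ such that $H_B$ is dense.

The variety $Z$ of pairs $(f,\varphi)$ with $\varphi:P^0\rightarrow B$ surjective and $\varphi f=0$ is a vector bundle of rank $\dim H-\dhom(P^1,B)$ over a non-empty open subset of $\Hom_A(P^0,B)$. So $Z$ is irreducible of dimension $\dim H+x(B)$. It dominates $H$, so the fibres over a dense open subset of $H$ have dimension $x(B)$. But the fibre over any $f\in H_B$ is a non-empty open subset of $\Hom_A(M_f,B)$, whose dimension exceeds $x(B)$ by \eqref{euler}. This is a contradiction.
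\end{proof}

\subsection{Critical posets and the Tits form}
A representation of a finite poset $S$ is a finite-dimensional vector space together with subspaces $K_s$ ($s\in S$) such that $K_s\subseteq K_t$ whenever $s\leqslant t$. Morphisms are the linear maps respecting these subspaces. The Tits form of $S$ is
\[q_S(d):=d_0^2+\sum_{s\leqslant t}d_sd_t-d_0\sum_{s}d_s.\]
The \emph{critical} posets are the disjoint unions of chains $(1,1,1,1)$, $(2,2,2)$, $(1,3,3)$, $(1,2,5)$, and the disjoint union of a four-element zigzag with a four-element chain.

\begin{proposition}[Kleiner \cite{Kl}, Drozd \cite{Dr}; see {\cite[2.6]{Ri}}]\label{kleiner}
The following are equivalent: $S$ has finitely many indecomposable representations; $S$ has no critical full subposet; $q_S(d)>0$ for every non-zero vector $d$ of non-negative integers.
\end{proposition}

\section{Algebras whose projectives are bricks}
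In this section, $A$ is E-finite and satisfies \eqref{star}. We first attach two posets to each vertex and restrict their shape. We then use these restrictions to construct the resolution.

Lemma \ref{inequality}, applied to $P_v$ and $P_w$, gives $\dim_Ke_vAe_w\leqslant1$ for $v\neq w$. We choose $p_{vw}$ spanning $e_vAe_w$, with $p_{vv}=e_v$. Thus $p_{vw}=0$ if $e_vAe_w=0$. Every non-zero product $p_{vx}\cdots p_{yw}$ is a non-zero scalar multiple of $p_{vw}$, and $p_{vw}p_{wv}=0$ for $v\neq w$. It follows that for each vertex $t$ we have two posets:
\begin{align*}
\Pi^+(t)&:=\{v\mid p_{tv}\neq0\},&& v\leqslant w\iff p_{tv}p_{vw}\neq0,\\
\Pi^-(t)&:=\{v\mid p_{vt}\neq0\},&& v\leqslant w\iff p_{vw}p_{wt}\neq0.
\end{align*}
The vertex $t$ is the least element of $\Pi^+(t)$ and the greatest element of $\Pi^-(t)$. Such divisibility orders are familiar from the theory of ray categories \cite{BGRS}.

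\begin{remark}\label{interval}
Suppose that $v\leqslant u$ in one of these posets. Then $v\leqslant x\leqslant y\leqslant u$ holds there if and only if $p_{vx}p_{xy}p_{yu}\neq0$. Hence the interval $[v,u]$, with its order, does not depend on the poset in which it is taken. Neither does the value $\mu(v,u)$ of the M\"obius function.
\end{remark}

\begin{lemma}\label{critical}
Let $t$ be a vertex.
\begin{enumerate}
\item[(1)] Neither $\Pi^+(t)$ nor $\Pi^-(t)$ contains antichains $\{v_1,v_2\}$ and $\{w_1,w_2\}$ with $v_i<w_j$ for all $i,j$.
\item[(2)] $\Pi^-(t)$ contains no antichains $\{v_1,v_2,v_3\}$ and $\{w_1,w_2,w_3\}$ with $v_i<w_j$ for all $i\neq j$.
\item[(3)] $\Pi^-(t)$ contains no antichain with four elements.
\item[(4)] $\Pi^+(t)\setminus\{t\}$ contains no critical full subposet.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi$ be $\Pi^+(t)$ or $\Pi^-(t)$, and let $I$ be the annihilator of $e_tA$ or of $Ae_t$, respectively. Put $\bar A:=A/I$ and $\bar P_v:=e_v\bar A$. For $v,w\in\Pi$, the space $\Hom_{\bar A}(\bar P_w,\bar P_v)=e_v\bar Ae_w$ has dimension one if $v\leqslant w$, and is zero otherwise. We apply Lemma \ref{inequality} to $\bar A$.

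For (1) and (2), take $\bar P^0=\bigoplus\bar P_{v_i}$ and $\bar P^1=\bigoplus\bar P_{w_j}$. This gives $2+2>4$ and $3+3>6$, respectively, which is absurd. For an antichain $\{v_1,\dots,v_4\}$ as in (3), take $\bar P^0=\bigoplus\bar P_{v_i}$ and $\bar P^1=\bar P_t^2$. This gives $4+4>8$.

For (4), put $S:=\Pi^+(t)\setminus\{t\}$ and take $\bar P^0=\bar P_t^{d_0}$ and $\bar P^1=\bigoplus_{s\in S}\bar P_s^{d_s}$. The inequality reads $q_S(d)>0$, so Proposition \ref{kleiner} applies.
\end{proof}

For $X\in\Fac P_v$ and $w\in\Pi^+(v)\setminus\{v\}$, we put $K_w(X):=\{m\in Xe_v\mid mp_{vw}=0\}$.

\begin{proposition}\label{local-finite}
The assignment $X\mapsto(Xe_v;K_w(X))$ is a fully faithful functor from $\Fac P_v$ to the representations of $\Pi^+(v)\setminus\{v\}$. In particular, $\Fac P_v$ contains only finitely many indecomposable modules, up to isomorphism.
\end{proposition}
\begin{proof}
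If $w\leqslant w'$, then $p_{vw'}$ is a multiple of $p_{vw}p_{ww'}$, so $K_w(X)\subseteq K_{w'}(X)$. The functor is faithful because $Xe_w=Xp_{vw}$ for every vertex $w$. Let $\varphi:Xe_v\rightarrow Ye_v$ be a linear map respecting the subspaces. Then $mp_{vw}\mapsto\varphi(m)p_{vw}$ is well defined for every $w$. These maps commute with each $p_{ww'}$, since $p_{vw}p_{ww'}\in Kp_{vw'}$. So the functor is full. The last claim follows from Lemma \ref{critical} (4) and Proposition \ref{kleiner}.
\end{proof}

Next we look at the morphisms ending at a vertex $u$. For $a\in\Pi^-(u)$, we write $D(a):=\{v\in\Pi^-(u)\mid v\leqslant a\}$.

\begin{lemma}\label{numbering}
The maximal elements of $\Pi^-(u)\setminus\{u\}$ can be numbered $a_1,\dots,a_d$ so that, for each $j$, the set $D(a_j)\cap\bigcup_{i<j}D(a_i)$ is either empty or equal to $D(m_j)$ for some element $m_j$.
\end{lemma}
\begin{proof}
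We have $d\leqslant3$ by Lemma \ref{critical} (3). For distinct maximal elements $a$ and $b$, the set $D(a)\cap D(b)$ is a chain by Lemma \ref{critical} (1). So it is empty or of the form $D(m)$. This settles $d\leqslant2$.

Let $d=3$. If some numbering satisfies $D(a_1)\cap D(a_3)\subseteq D(a_2)$, then it has the required property. Otherwise, for each $i$ there is an element $v_i$ which lies below both $a_j$ with $j\neq i$, but not below $a_i$. These elements form an antichain, because $v_i\leqslant v_j$ with $i\neq j$ would give $v_i\leqslant a_i$. This contradicts Lemma \ref{critical} (2).
\end{proof}

We fix such a numbering for every $u$. Now let $N$ be any module. For $p_{vu}\neq0$, we consider the submodule
\[N(v,u):=Np_{vu}A\subseteq N,\]
which lies in $\Fac P_u$. For $x\in[v,u]$, we have
\begin{equation}\label{inclusions}
N(v,u)\subseteq N(v,x)\cap N(x,u),\qquad\text{and}\qquad N(v,u)\subseteq\rad N(v,x)\ \text{ if }x\neq u.
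\end{equation}

\begin{lemma}\label{split}
Whenever $m_j$ is defined, $N(m_j,u)$ is a direct summand of $N(a_j,u)$.
\end{lemma}
\begin{proof}
Put $m:=m_j$, $X:=N(m,u)$ and $Y:=N(a_j,u)$. There is $i<j$ with $m\leqslant a_i$. Then $a_i$ and $a_j$ are incomparable elements of $[m,u]$. By Remark \ref{interval}, they are also incomparable and smaller than $u$ in $\Pi^+(m)$. Lemma \ref{critical} (1) now shows that
\[\Gamma:=\{w\in\Pi^+(m)\mid w>u\}=\{w\neq u\mid p_{mu}p_{uw}\neq0\}\]
is a chain in $\Pi^+(m)$. By Remark \ref{interval}, it is a chain in $\Pi^+(u)$ as well. So the subspaces $K_w(Y)$ with $w\in\Gamma$ form a flag in $Ye_u$.

Choose a basis of $Ye_u$ such that $Xe_u$ and all members of this flag are spanned by subsets of it. Let $\varphi:Ye_u\rightarrow Xe_u$ be the coordinate projection. For $w\in\Gamma$, it maps $K_w(Y)$ into $Xe_u\cap K_w(Y)=K_w(X)$. For every other $w\in\Pi^+(u)\setminus\{u\}$, we have $p_{mu}p_{uw}=0$, so $K_w(X)=Xe_u$. By Proposition \ref{local-finite}, $\varphi$ extends to a morphism $Y\rightarrow X$, and this morphism is the identity on $X$.
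\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{resolution}
Every module $N$ has an exact sequence $0\rightarrow V^1\rightarrow V^0\rightarrow N\rightarrow0$ in which $V^0$ and $V^1$ are direct sums of modules from $\Fac P_1,\dots,\Fac P_n$.
\end{theorem}
\begin{proof}
For each $u$ and $j$, use Lemma \ref{split} to write $N(a_j,u)=N(m_j,u)\oplus C_{u,j}$. If $m_j$ is not defined, put $C_{u,j}:=N(a_j,u)$. We set
\[V^0:=\bigoplus_vN(v,v),\qquad V^1:=\bigoplus_{u,j}C_{u,j}.\]
The sum of the inclusions is a surjection $V^0\rightarrow N$. Let $Z$ be its kernel. We show that $V^1\simeq Z$.

(1) \emph{There is a surjection $V^1\rightarrow Z$.} Let $\iota_v:N(v,v)\rightarrow V^0$ be the canonical map. For $p_{vu}\neq0$, define
\[\psi_{vu}:N(v,u)\longrightarrow Z,\qquad y\longmapsto\iota_v(y)-\iota_u(y).\]
An element $z\in Ze_u$ has components $z_v\in Np_{vu}$ with $\sum_vz_v=0$, so $z=\sum_v\psi_{vu}(z_v)$. Since $\psi_{uu}=0$, the module $Z$ is the sum of the images of the $\psi_{vu}$ with $v\neq u$.

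For $x\in[v,u]$ and $y\in N(v,u)$, we have $\psi_{vu}(y)=\psi_{vx}(y)+\psi_{xu}(y)$. By \eqref{inclusions}, this gives
\begin{equation}\label{congruence}
\psi_{vu}(y)\equiv\psi_{xu}(y)\pmod{\rad Z}\qquad\text{if }x\neq u.
\end{equation}
Hence the images of the maps $\psi_{a_ju}$ already span $Z$ modulo $\rad Z$.

Let $\psi:V^1\rightarrow Z$ be given on $C_{u,j}$ by $\psi_{a_ju}$. If $m_j$ is defined, choose $i<j$ with $m_j\leqslant a_i$. For $y\in N(m_j,u)$, two applications of \eqref{congruence} give $\psi_{a_ju}(y)\equiv\psi_{m_ju}(y)\equiv\psi_{a_iu}(y)$. By induction on $j$, the image of each $\psi_{a_ju}$ lies in $\psi(V^1)+\rad Z$. So $\psi$ is surjective by Nakayama's lemma.

(2) \emph{The modules $V^1$ and $Z$ have the same dimension.} For $v<u$ in $\Pi^-(u)$, put
\[\lambda(v,u):=\#\{j\mid a_j=v\}-\#\{j\mid m_j=v\}.\]
By Lemma \ref{numbering}, $v\in D(m_j)$ holds exactly when $v\in D(a_j)$ and $j$ is not the least index with this property. Therefore $\sum_{v\leqslant x<u}\lambda(x,u)=1$. The same recursion characterizes $-\mu(-,u)$, so $\lambda(v,u)=-\mu(v,u)$.

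Fix a vertex $w$, and put $r_v:=\dim_KNp_{vw}$. The space $N(v,u)e_w=Np_{vu}p_{uw}$ has dimension $r_v$ if $v\leqslant u$ in $\Pi^-(w)$, and is zero otherwise. Using Remark \ref{interval} and summing in $\Pi^-(w)$, we obtain
\[\dim_KV^1e_w=-\sum_{v<w}r_v\sum_{v<u\leqslant w}\mu(v,u)=\sum_{v<w}r_v=\dim_KV^0e_w-\dim_KNe_w.\]
The right-hand side is $\dim_KZe_w$. Hence $\psi$ is an isomorphism.
\end{proof}

\section{Proof of the conjectures}
In this section, we use the resolutions to bound the length of torsion filtrations of the modules $M_f$ with $f$ rigid. A quadratic form then shows that every real vector lies in the $g$-vector fan. Resolutions of length one by a fixed module go back to Auslander \cite{Au}; see also \cite{Wei}.

\begin{lemma}\label{layers}
Let $V=V_1\oplus\cdots\oplus V_r$ with all $V_i$ indecomposable and $A\in\add V$. Suppose that every module $N$ has an exact sequence $0\rightarrow V^1\rightarrow V^0\rightarrow N\rightarrow0$ with $V^0,V^1\in\add V$. Let $f$ be rigid and $M:=M_f$. Let $\mathcal{T}_1\subseteq\cdots\subseteq\mathcal{T}_m$ be torsion classes whose torsion submodules satisfy
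\[t_1M\subsetneq t_2M\subsetneq\cdots\subsetneq t_mM.\]
Then $m\leqslant r+1$.
\end{lemma}
\begin{proof}
Put $x:=[f]$ and $N_s:=M/t_sM$. Choose resolutions $0\rightarrow V^1_s\rightarrow V^0_s\rightarrow N_s\rightarrow0$ as in the statement. For any module $Y$,
\begin{equation}\label{bound}
\dhom(V_s^0,Y)-\dhom(V_s^1,Y)\leqslant\dhom(N_s,Y),
\end{equation}
with equality if $\Ext_A^1(N_s,Y)=0$. Consider the functions
\[\phi_s(Y):=x(Y)-\dhom(V_s^0,Y)+\dhom(V_s^1,Y).\]
Since $A\in\add V$, they all lie in the span of the $r$ functions $\dhom(V_i,-)$. Note that $x(N_l)=\dhom(M,N_l)$ for all $l$, by Lemma \ref{tropical} (1).

Let $s\leqslant l$. Then $\Hom_A(t_sM,N_l)=0$. Hence $\Hom_A(N_s,N_l)=\Hom_A(M,N_l)$, and $\Ext_A^1(N_s,N_l)$ embeds in $\Ext_A^1(M,N_l)\subseteq\E(f,N_l)=0$. So \eqref{bound} is an equality for $Y=N_l$, and $\phi_s(N_l)=0$.

On the other hand, the projection $M\rightarrow N_{s-1}$ does not vanish on $t_sM$. So $\dhom(N_s,N_{s-1})<\dhom(M,N_{s-1})$, and \eqref{bound} gives $\phi_s(N_{s-1})>0$.

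Thus the matrix $(\phi_{s+1}(N_l))_{1\leqslant s,l\leqslant m-1}$ is triangular with non-zero diagonal. It follows that $\phi_2,\dots,\phi_m$ are linearly independent, and $m-1\leqslant r$.
\end{proof}

Step (4) of the next proof follows the classical argument, due to Drozd, that a weakly positive unit form has finitely many positive roots (see \cite[1.0]{Ri}).

\begin{proposition}\label{complete}
If $A$ is E-finite and satisfies \eqref{star}, then the cones $C(f)$ cover $\mathbb{R}^n$.
\end{proposition}
\begin{proof}
Let $V$ be the direct sum of the indecomposable modules in $\Fac P_1,\dots,\Fac P_n$, one from each isomorphism class. By Proposition \ref{local-finite} there are finitely many of them, say $r$. By Theorem \ref{resolution}, Lemma \ref{layers} applies to $V$. For each $x\in\mathbb{Z}^n$, choose a rigid presentation $f_x$ of class $x$ and put $M_x:=M_{f_x}$.

Fix $0\neq\theta\in\mathbb{R}^n$, and let $W$ be the smallest subspace of $\mathbb{R}^n$ which is defined over $\mathbb{Q}$ and contains $\theta$. Then $\theta$ lies in no proper rational subspace of $W$. We construct a rigid $f$ with $\theta\in C(f)$.

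(1) \emph{Approximation of $\theta$ from below.} Every rational vector lies in the $n$-dimensional cone of some silting presentation, by Proposition \ref{air}. So the rational interior points of these cones are dense in $\mathbb{R}^n$. Choose such points
\[\eta_1\leqslant\eta_2\leqslant\cdots\]
which converge to $\theta$ and are strictly smaller than $\theta$ in every coordinate. A positive multiple of $\eta_k$ is the class of a silting presentation $g_k$. By Proposition \ref{air} (3) and Lemma \ref{tropical} (3),
\[\mathcal{T}_k:=\Fac M_{g_k}=\{X\mid\eta_k(X')\geqslant0\text{ for all quotients }X'\text{ of }X\}.\]
So $\mathcal{T}_1\subseteq\mathcal{T}_2\subseteq\cdots$ is a chain of torsion classes. Let $t_k$ be the torsion functor of $\mathcal{T}_k$, and put $N_k(x):=M_x/t_kM_x$.

(2) \emph{The dimension vector of $N_k(x)$ is linear near $\theta$.} Let $h$ be an indecomposable summand of $g_k$. Then $\Hom_A(M_h,N_k(x))=0$. Also $\E(h,t_kM_x)=0$, so $\E(h,N_k(x))\simeq\E(h,M_x)$. By \eqref{euler} and Lemma \ref{tropical} (2),
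\begin{equation}\label{max}
[h](N_k(x))=-\dhom(M_x,\tau_h)=-\max_{Y\subseteq\tau_h}x(Y).
\end{equation}
The maximum runs over finitely many integral linear forms in $x$. Two of these forms that agree at $\theta$ agree on all of $W$. So the maximum is a single rational linear form on an open cone of $W$ around $\theta$.

The classes $[h]$ form a basis of $\mathbb{Z}^n$. Hence there are an open cone $U_k\subseteq W$ containing $\theta$ and a rational linear map $L_k:W\rightarrow\mathbb{R}^n$ such that
\[\underline{\dim}\,N_k(x)=L_kx\qquad\text{for all }x\in U_k\cap\mathbb{Z}^n.\]
Since $\eta_k$ is a positive combination of the classes $[h]$, equation \eqref{max} gives $\langle\eta_k,L_kx\rangle\leqslant0$ for these $x$. By homogeneity and continuity,
\begin{equation}\label{negative}
\langle\eta_k,L_k\theta\rangle\leqslant0.
\end{equation}

(3) \emph{The maps $L_k$ are eventually constant.} Suppose that $L_k\neq L_{k+1}$ for $r+1$ indices $k_1<\cdots<k_{r+1}$. Choose a lattice point $x$ in $\bigcap_{k\leqslant k_{r+1}+1}U_k$ outside the proper subspaces $\mathsf{ker}(L_{k_i}-L_{k_i+1})$ of $W$. Then
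\[t_{k_1}M_x\subsetneq\cdots\subsetneq t_{k_{r+1}}M_x\subsetneq t_{k_{r+1}+1}M_x,\]
contrary to Lemma \ref{layers}. So there are $k_0$ and $L$ with $L_k=L$ for all $k\geqslant k_0$.

(4) \emph{We have $M_x\in\mathcal{T}_{k_0}$ for all $x\in U_{k_0}\cap\mathbb{Z}^n$.} Consider the rational quadratic form $q(x):=\langle x,Lx\rangle$ on $W$. For $x\in U_{k_0}\cap\mathbb{Z}^n$, Lemma \ref{tropical} (1) gives
\begin{equation}\label{form}
q(x)=x(N_{k_0}(x))=\dhom(M_x,N_{k_0}(x)).
\end{equation}
Hence $q\geqslant0$ on $U_{k_0}$. Letting $k\rightarrow\infty$ in \eqref{negative} gives $q(\theta)\leqslant0$. So $\theta$ is a local minimum of $q$, and therefore lies in the radical of the associated symmetric bilinear form. This radical is a rational subspace of $W$, so it is all of $W$, and $q=0$. By \eqref{form}, the projection $M_x\rightarrow N_{k_0}(x)$ is zero, as claimed.

(5) \emph{Construction of $f$.} Choose rational points $y_1,\dots,y_c\in U_{k_0}$ which have $\theta$ in their convex hull and are so close to $\theta$ that $y_i\geqslant\eta_{k_0}$. Let $x_i\in\mathbb{Z}^n$ be a positive multiple of $y_i$. For any quotient $X'$ of $M_{x_j}$, step (4) gives $y_i(X')\geqslant\eta_{k_0}(X')\geqslant0$. By Lemma \ref{tropical} (3), $\E(f_{x_i},M_{x_j})=0$ for all $i,j$. Hence $f:=\bigoplus_if_{x_i}$ is rigid, and $\theta\in C(f)$.
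\end{proof}

\begin{theorem}\label{main}
If $A$ satisfies \eqref{star}, then the following are equivalent.
\begin{enumerate}
\item[(1)] $A$ is $\tau$-tilting finite.
\item[(2)] $A$ has only finitely many bricks in each dimension.
\item[(3)] $A$ is E-finite.
\end{enumerate}
\end{theorem}
\begin{proof}
Propositions \ref{finite} and \ref{discrete} give $(1)\Rightarrow(2)\Rightarrow(3)$ for any algebra. The implication $(3)\Rightarrow(1)$ follows from Propositions \ref{complete} and \ref{finite}.
\end{proof}

\begin{remark}
We do not prove the conjectures for arbitrary algebras. Condition \eqref{star} enters only through Section 3, but it is needed there. For instance, $K[x,y]/(x,y)^2$ is $\tau$-tilting finite, although infinitely many indecomposable modules are generated at its only vertex.
\end{remark}

\subsection{Some applications}
We begin with three related conjectures: the stable version of the second brick-Brauer--Thrall conjecture \cite{Pf}, Enomoto's conjecture \cite{En} that a $\tau$-tilting infinite algebra has an infinite semibrick, and the conjecture that an algebra is $\tau$-tilting finite if almost all of its bricks have no self-extensions (see \cite{MP-rigid}).

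\begin{corollary}
Let $A$ be a $\tau$-tilting infinite algebra satisfying \eqref{star}.
\begin{enumerate}
\item[(1)] For some weight $\theta$, there are infinitely many $\theta$-stable modules of one dimension. In particular, $A$ has an infinite set of pairwise Hom-orthogonal bricks.
\item[(2)] There are infinitely many bricks $B$ of one dimension with $\Ext_A^1(B,B)\neq0$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{main}, some rational ray lies outside the $g$-vector fan. The main theorem of \cite{MP-E} states that any algebra with this property has infinitely many $\theta$-stable modules of dimension $d$, for some $\theta$ and $d$. Non-isomorphic $\theta$-stable modules are Hom-orthogonal bricks, which proves (1).

A module without self-extensions has an open orbit in its module variety, so there are finitely many such modules in each dimension. Hence (2) follows from Theorem \ref{main}.
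\end{proof}

Next, we treat some algebras which do not satisfy \eqref{star}.

\begin{proposition}
The conditions of Theorem \ref{main} are also equivalent for the trivial extension $T\ltimes DT$ of a triangular algebra $T$, and for the tensor product $R\otimes_KT$ of a local algebra $R$ with a triangular algebra $T$.
\end{proposition}
\begin{proof}
Let $A$ be one of these algebras, and let $J$ be the ideal generated by all $\rad(e_vAe_v)$. If $A$ is E-finite, then $A/J$ is E-finite by Lemma \ref{inequality}. It satisfies \eqref{star}, so it has finitely many bricks. It is therefore enough to show that $J$ annihilates every brick $B$.

For $A=T\ltimes DT$, the space $\rad(e_vAe_v)$ is spanned by the linear form on $T$ which is $1$ on $e_v$ and vanishes on $\rad T$ and on the other $e_w$. This element is central and has square zero, so it annihilates $B$.

For $A=R\otimes_KT$, let $i$ be maximal with $B(\rad R)^i\neq0$, and suppose that $i\geqslant1$. Choose $\rho\in(\rad R)^i$ with $B\rho\neq0$. For $\sigma\in\rad R$, both $\rho\sigma$ and $\sigma\rho$ annihilate $B$. So multiplication by $\rho$ is a non-zero nilpotent endomorphism of $B$, which is impossible. Hence $i=0$ and $BJ=0$.
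\end{proof}

Lastly, Theorem \ref{main} provides a finite certificate for $\tau$-tilting infiniteness.

\begin{corollary}
There is an algorithm which decides whether a triangular algebra over $\overline{\mathbb{Q}}$, given by a quiver with relations, is $\tau$-tilting finite.
\end{corollary}
\begin{proof}
We run two searches in parallel. The first looks for finitely many rigid presentations, each given as a direct sum, such that the cones spanned by the classes of their summands cover $\mathbb{R}^n$. By Proposition \ref{finite}, it stops exactly when $A$ is $\tau$-tilting finite. The second runs through the pairs $P^0,P^1$ without a common summand, and stops when \eqref{tangent} is not surjective for the map $f$ with indeterminate coefficients. By Theorem \ref{main}, it stops exactly when $A$ is $\tau$-tilting infinite.
\end{proof}

\section{An example}
The following example shows that the posets of Section 3 do not decide $\tau$-tilting finiteness by themselves. It also shows that representation-finiteness cannot be added to the conditions of Theorem \ref{main}.

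\begin{example}
Let $Q$ be the quiver
\[\xymatrix@C=1.3cm@R=0.35cm{
1\ar[dr]^{\alpha}\ar[dd]_{\gamma}&&&4\ar[dl]_{\alpha'}\ar[dd]^{\gamma'}\\
&2\ar[dl]^{\beta}\ar[r]^{\delta}&5\ar[dr]_{\beta'}&\\
3&&&6}\]
and consider the triangular string algebras
\[A:=KQ/\langle\alpha\beta,\alpha'\beta'\rangle,\qquad A':=A/\langle\alpha\delta\beta'\rangle.\]
For both algebras, each $\Pi^\pm(t)\setminus\{t\}$ is a disjoint union of at most two chains. So both satisfy all the conclusions of Lemma \ref{critical}.

(1) The algebra $A$ is $\tau$-tilting infinite. Take $P^0=P_1\oplus P_2\oplus P_4$ and $P^1=P_3\oplus P_5\oplus P_6$. Both endomorphism algebras have dimension $4$, while $\Hom_A(P^1,P^0)$ has the basis
\[\gamma,\ \alpha\delta,\ \alpha\delta\beta',\ \beta,\ \delta,\ \delta\beta',\ \alpha',\ \gamma'.\]
So \eqref{tangent} is never surjective, and the lattice point $(1,1,-1,1,-1,-1)$ lies outside the $g$-vector fan.

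(2) The algebra $A'$ is representation-infinite and $\tau$-tilting finite. A band must go round the two triangles alternately, crossing $\delta$ in between. Half of its crossings are adjacent to $\alpha$ and half are adjacent to $\beta'$. In $A'$, no crossing is adjacent to both. Hence, up to rotation and inversion, the only band is
\[\delta\,\beta'\,(\gamma')^{-1}\alpha'\,\delta^{-1}\alpha^{-1}\gamma\,\beta^{-1}.\]
The string module of $\delta$ is both a quotient and a submodule of each corresponding band module, so none of them is a brick. By \cite[Theorem 1.1]{STV}, a special biserial algebra is $\tau$-tilting finite if and only if no band module is a brick. This proves the claim.
\end{example}

\end{document}
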